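\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{step}{Step}[section]
\newtheorem{ppart}{Part}[section]
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\om}{\omega}\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\we}{\wedge}\newcommand{\hh}{\mathfrak h}
\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}

\title[Hyperbolic special Lagrangians]{Infinitely many hyperbolic special Lagrangians in one Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
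We construct a compact, simply connected Calabi--Yau threefold with a single Ricci flat K\"ahler metric that contains infinitely many embedded special Lagrangians, each diffeomorphic to a closed hyperbolic 3--manifold, and no two diffeomorphic to each other. They are obtained by sweeping hyperk\"ahler rotated holomorphic curves around the equator of $\PP^1$.
\end{abstract}

\maketitle

Let $X$ be a Calabi--Yau threefold with Ricci flat K\"ahler form $\om$ and holomorphic volume form $\Om$. A 3--dimensional submanifold is \emph{special Lagrangian} if $\om$ and $\im\Om$ both vanish on it \cite{HL}. Bryant \cite{Br} showed that every closed, oriented 3--manifold occurs in this way if $X$ is allowed to be incomplete. Much less is known when $X$ is compact and simply connected. This article addresses the following question: is the topology of the special Lagrangians in a given $(X,\om,\Om)$ bounded? In particular, can they include aspherical manifolds of arbitrarily large simplicial volume?

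The classical compact examples are real loci; see \cite{AP,CPS} for recent work. These cannot answer the question, since $(X,\om)$ has only finitely many isometries. Analysis near a degeneration has produced vanishing spheres (Hein and Sun \cite{HS}) and tori (Li \cite{Li}), and Joyce \cite{J} describes how to form connected sums. Mak and Ruddat \cite{MR} build many graph manifolds that are Lagrangian but are not known to be special. In the other direction, Viterbo and Eliashberg proved that a uniruled threefold has no hyperbolic Lagrangian at all \cite[Section 1.7]{EGH}.

The closest earlier work is by Chiu and Lin \cite{CL}, who follow a proposal of Donaldson and Scaduto \cite{DS}. They start with a loop in the base of a K3 fibration and a family of special Lagrangian surfaces over it. If the loop is a geodesic for the period of the surfaces, and if the family obeys an integrability condition, they obtain a special Lagrangian mapping torus once the fibers are small enough. Their examples are copies of $S^1\times S^2$, and they leave open whether such loops exist for surfaces of higher genus.

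We construct such a loop, with pseudo-Anosov monodromy, in a fibration by abelian surfaces. We then obtain infinitely many special Lagrangians from it without shrinking the fibers any further.

\begin{theorem}
There is a simply connected, projective Calabi--Yau threefold $X$, a holomorphic volume form $\Om$, and an ample class whose Ricci flat K\"ahler form $\om$ has the following property. For every sufficiently large integer $m$ there is a closed, connected, embedded special Lagrangian $L_m\subset(X,\om,\Om)$, and:
\begin{itemize}
\item $L_m$ fibers over the circle with pseudo-Anosov monodromy and fiber of genus $dm^4+1$. It carries a hyperbolic metric, whose volume is $dm^4v_0$. Here $d$ and $v_0$ are positive and independent of $m$.
\item As $m\to\infty$, the $L_m$ converge in the Hausdorff sense to a smooth real hypersurface in $X$.
\end{itemize}
\end{theorem}

The threefold is one of Schoen's fiber products \cite{Sc}. The hyperbolic metric is not the induced one. The method says nothing about the quintic, or about homology spheres.

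The construction comes from an idea of Taubes \cite{T}. He uses hyperk\"ahler rotated coordinates, in which holomorphic curves are Lagrangian, to build Lagrangian surfaces in $\C^2$. When such a surface is preserved by the monodromy $-1$ of $O(-1)\oplus O(-1)$ around the equator of $\PP^1$, he sweeps it around the equator to get a Lagrangian 3--manifold. Here $\C^2$ is replaced by a 4--torus, and $-1$ by a monodromy of infinite order. No surface is then exactly invariant. However, the rotated theta divisor is invariant up to an exact isotopy, and that is enough. As in \cite{T}, there is a period that must vanish and there are double points to be dealt with.

The article has four sections. Section \ref{s1} builds $X$ from a braid with three strands. Section \ref{s2} constructs hyperbolic Lagrangians in a model for a neighborhood of the fibers over the equator. Section \ref{s3} places the model in $(X,\om)$ and solves an averaged form of the special Lagrangian equation. Section \ref{s4} solves the true equation, using a two-scale expansion of the kind familiar from homogenization theory \cite{BLP}.

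\section{The construction of the threefold}\label{s1}

Write the coordinate on $\PP^1$ as $\zeta=e^{iw}$ with $w=s+iy$, so that the equator is $y=0$. The construction takes three steps.

\begin{step}
This step describes the braid. Fix a small $\nu>0$, and on the equator set
\[
r=2\cos s,\qquad D=1-2\cos s+i\nu\sin s\,(1-3\cos s).
\]
The function $D$ is real only where $s=0$, $s=\pi$ or $\cos s=1/3$. There $(D,r^2)$ is $(-1,4)$, $(3,4)$ and $(1/3,4/9)$ respectively. So the three points $r$ and $\pm\sqrt D$ are always distinct, and they trace a braid.

Order the strands by real part. The real parts of $\pm\sqrt D$ agree only at $s=0$, where $D$ crosses the negative axis counterclockwise. The real part of $r$ meets that of another strand four times. This happens near the simple zeros $2\pi/5$, $4\pi/5$, $6\pi/5$, $8\pi/5$ of $4\cos^2s-(1-2\cos s)$, and $\im D$ has signs $+,+,-,-$ there. Starting just before $s=0$, the braid therefore reads
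\[
\sigma_1\,\sigma_2^{-1}\,\sigma_1\,\sigma_1\,\sigma_2^{-1}.
\]
The action on the first homology of the double branched cover sends $\sigma_1$ to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\sigma_2^{-1}$ to $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. It sends this braid to $\left(\begin{smallmatrix}7&5\\4&3\end{smallmatrix}\right)$, and a full twist to $-1$.
\end{step}

\begin{step}
The functions $\zeta r$ and $\zeta^2D$ are polynomials in $\zeta$ of degrees 2 and 4. Thus $z^2=(x-\zeta r)(x^2-\zeta^2D)$ has the form
\[
z^2=x^3+q_2(\zeta)x^2+q_4(\zeta)x+q_6(\zeta),\qquad \deg q_j\le j .
\]
On the equator the roots are those of the previous step multiplied by $\zeta$, which adds a full twist. So the monodromy around the equator has trace $-10$.

Perturb the $q_j$ slightly and generically. The result is a rational elliptic surface $E$ with twelve nodal fibers and the same monodromy. No singular value lies on the equator, and no two are exchanged by $\zeta\mapsto1/\bar\zeta$. Let $E^*$ be the surface with coefficients $\zeta^j\,\overline{q_j(1/\bar\zeta)}$. It has no singular value in common with $E$. By Schoen \cite{Sc}, the fiber product
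\[
\pi\colon X=E\times_{\PP^1}E^*\to\PP^1
\]
is a smooth, simply connected, projective Calabi--Yau threefold. Take $\Om=d\zeta\we(dx/z)\we(dx^*/z^*)$.

On each of $E$ and $E^*$, the zero section plus twice a fiber is ample by Nakai's criterion. Let $\mathcal H$ be the sum of the pullbacks of these two classes to $X$, and let $\mathcal F$ be the class of a fiber of $\pi$. The ample class in the theorem is $\mathcal H+k\mathcal F$, for any sufficiently large integer $k$.
\end{step}

\begin{step}
This step describes $X$ near the equator. There the map $(x,z)\mapsto(\zeta^2\bar x,\zeta^3\bar z)$ is an antiholomorphic group isomorphism from the fiber of $E$ to that of $E^*$. It identifies the first homology of the fiber of $X$ with $V=W\oplus W$, where $W\cong\Z^2$ is that of the fiber of $E$.

Let $T=V_\R/V$. Over an annulus $|y|<y_0$, the threefold consists of pairs $(w,v)$ with $v\in T$, modulo
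\begin{equation}\label{glue}
(w,v)\sim(w+2\pi,Av).
\end{equation}
Here $A$ acts on both copies of $W$ by the same matrix of determinant $1$ and trace $-10$. The local translations $v\mapsto v+v_0$ are holomorphic. Moreover, $\Om=dw\we\Om_w$, where $\Om_w$ is a constant 2--form on $T$ for each $w$.

For a fixed real $s$, write $dx/z=a+ib$, and use subscripts for the two copies of $W$. The form $dx^*/z^*$ corresponds to $\zeta^{-1}(a-ib)$, so $\Om_s=i(a_1+ib_1)\we(a_2-ib_2)$. In particular,
\[
\im\Om_s=a_1\we a_2+b_1\we b_2 .
\]
Let $\alpha$ be the positive number such that $a\we b/\alpha$ is the intersection form on $W$. The class $\mathcal H$ restricts to the fiber as that of
\[
\om_T=\alpha^{-1}(a_1\we b_1-a_2\we b_2).
\]
Introduce also
\[
\theta_0=\alpha^{-1}\bigl(2a_1\we b_1+2a_2\we b_2+3a_1\we b_2+3a_2\we b_1\bigr).
\]
Both forms are expressed through the intersection form on $W$ alone. So they are integral, independent of $s$, and $A$--invariant. Direct multiplication gives
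\begin{equation}\label{orth}
\begin{gathered}
\theta_0\we\om_T=\theta_0\we\im\Om_s=\om_T\we\im\Om_s=0,\\
\theta_0^2=5\om_T^2,\qquad(\im\Om_s)^2=\alpha^2\om_T^2 .
\end{gathered}
\end{equation}
The identity $\theta_0\we\im\Om_s=0$ says that the equator is a geodesic for the period of $\theta_0$. It is the reason for pairing $E$ with its reflection.
\end{step}

\section{Lagrangians that fiber over the equator}\label{s2}

The model for a neighborhood of the fibers over the equator is
\[
N=\{(s,\eta,v)\in\R\times\R\times T\}\big/\,(s,\eta,v)\sim(s+2\pi,\eta,Av),
\]
with symplectic form $\om_N=ds\we d\eta+\om_T$. Let $Y\subset N$ be the hypersurface $\eta=0$. This section constructs hyperbolic Lagrangians in $N$, in six steps.

\begin{step}\label{lattice}
This step finds a lattice on which a multiple of $\theta_0$ is unimodular. Since $A^2+10A+1=0$, the operator $M=(A+5)/2$ obeys $M^2=6$. This makes $W_\Q$ a line over $K=\Q(\sqrt6)$, and we identify it with $K$. Use a bar for conjugation in $K$, and let $\ell\colon K\to\Q$ be the coefficient of $\sqrt6$. The intersection form on $W_\Q$ is then a rational multiple of $\ell(\bar uu')$. So $\theta_0$ is a rational multiple of $\theta=\ell\circ\hh$, where $\hh$ is the Hermitian form on $V_\Q=K^2$ with matrix $\left(\begin{smallmatrix}2&3\\3&2\end{smallmatrix}\right)$. Note that
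\begin{equation}\label{hM}
\theta(v,Mv)=\hh(v,v).
\end{equation}

The vectors $e_1=(1,0)$ and $e'=(-3,2)$ are $\hh$--orthogonal, with squares $2$ and $-10$. The equation $i^2-6j^2=5k^2$ has no nonzero integer solution, by descent modulo 3. So $5$ is not a norm from $K$, and
\begin{equation}\label{aniso}
\hh(v,v)\neq0\quad\text{for all nonzero }v\in V_\Q .
\end{equation}

Put $e_2=\frac{3+\sqrt6}2e_1+\frac{1+\sqrt6}{10}e'$. The matrix of $\hh$ in the basis $e_1,e_2$ is
\[
\begin{pmatrix}2&3+\sqrt6\\3-\sqrt6&2\end{pmatrix},
\]
which has determinant 1. Let $\Lambda_0$ be the $\Z[\sqrt6]$--span of $e_1$ and $e_2$. Then $\theta$ is unimodular on $\Lambda_0$. All traces from $\Z[\sqrt6]$ are even, so $\hh(v,v)$ is even on $\Lambda_0$.

Let $G$ be the special unitary group of $\hh$. For $\gamma\in G(\Q)$, the lattice $\Lambda=\gamma\Lambda_0$ inherits these properties:
\begin{equation}\label{props}
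M\Lambda\subset\Lambda,\qquad\theta\text{ is unimodular on }\Lambda,\qquad\theta(v,Mv)\in2\Z\text{ for }v\in\Lambda .
\end{equation}
In particular, $A=-5+2M$ preserves $\Lambda$ and is the identity modulo $2\Lambda$. Write $T'=V_\R/\Lambda$.
\end{step}

\begin{step}\label{rotate}
This step makes the hyperk\"ahler rotation. Call a constant 2--form $\beta$ \emph{allowed} if $\beta\we\om_T=\beta\we\theta=0$ and $\lambda^2\beta^2=\om_T^2$ for some $\lambda>0$. By \eqref{orth}, each $\im\Om_s$ is allowed.

If $\beta$ is allowed, then $\om_T+i\lambda\beta$ has square zero. It therefore has type $(2,0)$ for a complex structure on $V_\R$. The form $\theta$ has type $(1,1)$ and positive square, so it is positive either for this complex structure or for its negative. Let $J_\beta$ be the one for which it is positive. Then $(T',J_\beta,\theta)$ is a principally polarized abelian surface, and \emph{both $\om_T$ and $\beta$ vanish on its holomorphic curves}.

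Fix a map $\chi\colon\Lambda\to\{\pm1\}$ with $\chi(v+v')=(-1)^{\theta(v,v')}\chi(v)\chi(v')$. It factors through $\Lambda/2\Lambda$, so it is $A$--invariant. By the Appell--Humbert theorem, $\chi$ selects a theta divisor $\Theta(\beta)\subset T'$ that is invariant under $v\mapsto-v$. This divisor is Poincar\'e dual to $\theta$, and there are two possibilities \cite[Chapter 11]{BL}:
\begin{itemize}
\item It is a smooth curve of genus two. The inclusion then identifies its first homology with $\Lambda$, and its intersection form with $\pm\theta$.
\item It is a pair of elliptic curves that meet in one double point. The form $\theta$ has integral 1 on each.
\end{itemize}
The first condition is open, and where it holds $\Theta(\beta)$ depends smoothly on $\beta$.

Suppose that $\beta$ moves along a path on which $\Theta(\beta)$ is smooth. The velocity of this Lagrangian isotopy is a closed 1--form on $\Theta(\beta)$ that is invariant under $v\mapsto-v$. This involution acts as $-1$ on first cohomology. Hence all periods of the 1--form vanish, and \emph{the isotopy is exact}.
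\end{step}

\begin{step}
This step chooses $\gamma$ so that no $\Theta_s=\Theta(\im\Om_s)$ has a double point. Write $J_s$ for the corresponding complex structure. Since $\Theta_{s+2\pi}=A\Theta_s$, it is enough to consider $s\in[0,2\pi]$.

Restrict $\gamma$ to a compact neighborhood of the identity in $G(\R)$. A double point gives $v,v'\in\Lambda_0$ with $\theta(v,v')=1$ that span a complex line for $\gamma^{-1}J_s\gamma$. It follows that
\begin{equation}\label{wall}
\om_T(\gamma v,\gamma v')=0 .
\end{equation}
It also follows that $v\we v'$ has length 1 in the metric defined by $\theta$ and $\gamma^{-1}J_s\gamma$. These metrics form a compact family, so only finitely many bivectors $v\we v'$ can arise. The Cayley transform shows that $G(\Q)$ is dense near the identity in $G(\R)$. It therefore suffices to show, for each such bivector, that the polynomial equation \eqref{wall} does not hold on all of $G(\R)$.

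Split $V_\R=V_+\oplus V_-$ into the eigenspaces of $M$. Both are isotropic for $\theta$ and for $\om_T$. The group $G(\R)$ is $SL(V_+)$, acting on $V_-$ by the $\theta$--dual representation. Define $B\in\mathrm{End}(V_+)$ by $\om_T(u_+,u_-)=\theta(Bu_+,u_-)$. Then $B\ne0$, and $\tr B=0$ because $\om_T\we\theta=0$. The left side of \eqref{wall} equals $\tr(\gamma^{-1}B\gamma\,C)$, where
\[
Cu=\theta(u,v'_-)\,v_+-\theta(u,v_-)\,v'_+,\qquad\tr C=\theta(v,v')=1 .
\]
The conjugates of $B$ span the traceless matrices. So if \eqref{wall} held identically, $C$ would be the scalar $1/2$. Then $v_+$ and $v'_+$ would be independent, and taking $u=v_+$ would give $\theta(v_+,v_-)=0$. By \eqref{hM} this says $\hh(v,v)=0$, contrary to \eqref{aniso}.

Fix a good $\gamma$. Finally, divide $\Lambda$ by a positive integer and multiply $\theta$ by the square of that integer, so as to arrange $V\subset\Lambda$. This preserves \eqref{props}. Set $d=[\Lambda:V]$.
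\end{step}

\begin{step}
This step sweeps the curves around the equator. Let $N'$ be the version of $N$ with fiber $T'$. Use coordinates $(s,\xi,p)$ on it, so that its symplectic form is $ds\we d\xi+\om_T$.

Let $\dot p$ be the velocity of the isotopy $\Theta_s$. By Step \ref{rotate}, there is a unique function $H_s$ on $\Theta_s$ with $dH_s=-\iota_{\dot p}\om_T$ and with mean zero for the area form $\theta$. By uniqueness, $H_{s+2\pi}\circ A=H_s$. Thus
\[
L'=\{(s,H_s(p),p):p\in\Theta_s\}
\]
is a closed, embedded submanifold of $N'$. The form $ds\we d\xi+\om_T$ restricts to it as $ds\we(dH_s+\iota_{\dot p}\om_T)=0$, so $L'$ is Lagrangian. This is the usual Lagrangian suspension. Give $L'$ the volume form $\mu=ds\we\theta$.
\end{step}

\begin{step}
This step shows that $L'$ is hyperbolic. It is the mapping torus of a diffeomorphism $\varphi$ of a genus two surface, and $\varphi$ acts on first homology as $A^{\pm1}$ acts on $\Lambda$. No eigenvalue of $A$ is a root of unity. So $\varphi$ is not periodic, and no power of $\varphi$ fixes a nonseparating curve.

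Suppose that some power fixes an essential separating curve. Then a power $A^k$ with $k\neq0$ preserves a rank two summand $\Lambda_1\subset\Lambda$ on which $\theta$ is unimodular. Since $A^k$ generates $K$, the operator $M$ preserves $\Lambda_1$ too. In a symplectic basis of $\Lambda_1$ it has an integer matrix $\left(\begin{smallmatrix}i&j\\l&-i\end{smallmatrix}\right)$ with $i^2+jl=6$. The parity condition in \eqref{props} makes $j$ and $l$ even. Hence $i^2\equiv2$ modulo 4, which is impossible.

By the Nielsen--Thurston classification, $\varphi$ is pseudo-Anosov. Thurston's hyperbolization theorem for mapping tori \cite{O} then makes $L'$ hyperbolic. Let $v_0$ be its volume.
\end{step}

\begin{step}
For an integer $m\geq1$, the map
\begin{equation}\label{cover}
N\to N',\qquad(s,\eta,v)\mapsto(s,m^2\eta,mv)
\end{equation}
is a covering of degree $dm^4$ that multiplies the symplectic form by $m^2$. Let $L'_m$ be the inverse image of $L'$. It is an embedded Lagrangian in $N$. Its fibers over the circle are connected, because $\pi_1(\Theta_s)$ maps onto $\Lambda$. So they have genus $dm^4+1$, and $L'_m$ is hyperbolic with volume $dm^4v_0$. In particular, its monodromy is pseudo-Anosov.

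For large $m$, the manifold $L'_m$ is very close to $Y$ and nearly fills it. The remaining task is to deform it into a special Lagrangian.
\end{step}

\section{The Ricci flat metric near the equator}\label{s3}

Let $\om_\ve$ be the Ricci flat K\"ahler form in the class $\mathcal F+\ve\mathcal H$, which exists by Yau's theorem. The notation $O(\ve^\infty)$ means $O(\ve^n)$ in every $C^k$ norm for every $n$. The discussion has four parts.

\begin{ppart}\label{collapse}
This part places $N$ in $X$. Over a small disk in the annulus, $X$ is a quotient of the product of the disk with $\C^2$. Pull $\om_\ve$ back to this product, and then pull it back by the dilation of $\C^2$ by $\ve^{-1/2}$. Gross, Tosatti and Zhang \cite[Section 4]{GTZ} prove that the resulting forms are bounded in every $C^k$ norm on compact sets, uniformly as $\ve\to0$. (They first translate by a local holomorphic section. After the dilation this translation is uniformly smooth, so it can be omitted.)

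In the coordinates $(w,v)$, it follows that any derivative of a coefficient of $\om_\ve$ that includes $k$ differentiations in $v$ is $O(\ve^{k/2})$. A function on $T$ differs from its mean by at most a constant times the supremum of its $k$th derivatives. So $\om_\ve$ differs by $O(\ve^\infty)$ from its average over the translations of $T$.

This average is a K\"ahler form. It is also invariant under $v\mapsto-v$, because that involution of $X$ preserves the K\"ahler class and hence $\om_\ve$. So the average has no mixed terms. It is the sum of $\ve\om_T$ and a form from the base.

Define the area form $\om_B=\rho\,ds\we dy$ on the annulus by $3\om_B\we\om_T^2=i\Om\we\bar\Om$. The Monge--Amp\`ere equation reads $\om_\ve^3=\ve^2c_\ve\,i\Om\we\bar\Om$, where $c_\ve$ tends to a positive limit. It follows that
\[
\om_\ve=c_\ve(\om_B+t\om_T)+O(t^\infty),\qquad t=\ve/c_\ve .
\]

For small $t$, define an embedding $\kappa_t$ of $\{|\eta|\le2\}\subset N$ into $X$ by
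\[
\kappa_t(s,\eta,v)=(s+iy,v),\qquad\int_0^y\rho(s,y')\,dy'=t\eta .
\]
It pulls the K\"ahler form $\om_B+t\om_T$ back to $t\om_N$. Thus $\ve^{-1}\kappa_t^*\om_\ve-\om_N=O(t^\infty)$. This difference is exact. Indeed, it is exact on $T$, and $H^2(N;\R)$ injects into $H^2(T;\R)$ because $A-1$ is invertible. So it has a primitive of size $O(t^\infty)$. Moser's argument now gives an embedding $\kappa$ of $\{|\eta|<1\}$, isotopic to $\kappa_t$, with
\begin{equation}\label{moser}
\kappa^*\om_\ve=\ve\om_N,\qquad\kappa^*\Om=\kappa_t^*\Om+O(t^\infty).
\end{equation}
Note that $\kappa_t^*\im\Om$ restricts to $Y$ as $ds\we\im\Om_s$.
\end{ppart}

\begin{ppart}\label{linear}
This part records two linear facts. Let $\Pi$ be a Lagrangian plane for a K\"ahler form $\om$ with complex structure $J$. Suppose that a vector $W$ obeys $\iota_W\om|_\Pi=-du$. Then $W=J\nabla u+W^\top$, where the gradient is taken in $\Pi$ and $W^\top\in\Pi$. Since $\Om$ has type $(3,0)$,
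\begin{equation}\label{mclean}
(\iota_W\im\Om)|_\Pi=\iota_{\nabla u}(\re\Om|_\Pi)+\iota_{W^\top}(\im\Om|_\Pi).
\end{equation}

For a function $f(s,v)$ on $Y$, define $X_f$ tangent to $T$ by $\iota_{X_f}\om_T=-d_vf$. The Hamiltonian vector field of $f$ on $N$ is $W_f=X_f+(\pa_sf)\pa_\eta$. For a closed 3--form $\Psi$ defined near $Y$, set
\[
\beta(s,v)=(\iota_{\pa_s}\Psi)|_T,\qquad\cD f=(\theta\we\mathrm{Lie}_{W_f}\Psi)|_Y=d(\theta\we\iota_{W_f}\Psi)|_Y .
\]
Here $\beta$ is evaluated on $Y$ and is viewed as a constant 2--form at each point.

Now suppose that $\Psi$ is the pullback of $\im\Om$ by an embedding that pulls some K\"ahler form back to $c\,\om_N$ with $c>0$. Suppose also that every $\beta(s,v)$ is allowed and has a smooth theta divisor $\Theta$. \emph{Then $\cD$ is, up to sign, a divergence form operator with positive definite symbol.}

To see this, fix a point of $Y$. For $p\in\Theta$, let $\Pi_p$ be the plane $\R\pa_s\oplus T_p\Theta$. Both $\om_N$ and $\Psi$ vanish on $\Pi_p$. So $\re\Om$ is nonzero on it, with a sign that does not depend on $p$. Wedging a constant 2--form with $\theta$ is the same as integrating it over $\Theta$. Hence \eqref{mclean} gives
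\begin{equation}\label{symbol}
df'\we\theta\we\iota_{W_f}\Psi=c\Bigl(\int_\Theta\langle df|_{\Pi_p},df'|_{\Pi_p}\rangle\,\iota_{\pa_s}\re\Om\Bigr)\,ds\we\frac{\theta^2}2 .
\end{equation}
This is symmetric in $f$ and $f'$. It is definite because the planes $\Pi_p$ span the tangent space of $Y$.
\end{ppart}

\begin{ppart}
The following standard perturbation lemma is used twice.

\begin{lemma}\label{ift}
Given $C$, every sufficiently large $n$ has the following property. Let $Z_\delta$ be closed, connected, oriented Riemannian manifolds of dimension at most 5, indexed by numbers $\delta\to0$. Assume that they have uniformly bounded geometry and volume at most $\delta^{-C}$. Let $P(f)$ be a smooth function of the point, $df$ and $\nabla df$. Assume that it is defined on a fixed ball in these variables, with all derivatives bounded independently of $\delta$. Suppose that:
\begin{itemize}
\item $\int P(f)=0$ for all $f$, and $\|P(0)\|_{C^4}=O(\delta^n)$.
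\item The linearization is $P'(0)f=\pm\dv(\mathbf a\,df)+Rf$. Here $\mathbf a$ is symmetric, $\mathbf a\geq\delta^C$, and $\|\mathbf a\|_{C^5}\le\delta^{-C}$. The operator $R$ has order at most two, and its coefficients are $O(\delta^{n-C})$ in $C^4$.
\end{itemize}
Then for small $\delta$ there is a smooth $f$ with $P(f)=0$ and $\|f\|_{C^3}\le\delta$.
\end{lemma}

\begin{proof}
Work with functions of mean zero. The geometry and volume bounds give a Poincar\'e inequality whose constant is at most a power of $1/\delta$. Energy estimates then show that $\dv(\mathbf a\,d\,\cdot)\colon H^6\to H^4$ has an inverse of norm at most $\delta^{-C'}$, where $C'\geq C$ depends only on $C$. For large $n$, the inverse of $P'(0)$ has at most twice this norm.

In these dimensions $H^4$ is an algebra and $H^6\subset C^3$, with uniform constants. So $\|P'(f)-P'(0)\|=O(\|f\|_{H^6})$ for small $f$. Also, $\|P(0)\|_{H^4}=O(\delta^{n-C})$. For large $n$, the map $f\mapsto f-P'(0)^{-1}P(f)$ is therefore a contraction of the ball of radius $\delta^{C'+2}$ in $H^6$. The equation is elliptic at the fixed point, so the fixed point is smooth.
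\end{proof}
\end{ppart}

\begin{ppart}\label{averaged}
This part solves the \emph{averaged equation}
\begin{equation}\label{avg}
(\theta\we\Phi^*\kappa^*\im\Om)|_Y=0
\end{equation}
for a symplectomorphism $\Phi$ of $N$ near the identity. Given a function $f$ on $Y$ that is small in $C^2$, set
\[
k_-(s,v)=(s,0,v-\tfrac12X_f),\qquad k_+(s,v)=(s,\pa_sf,v+\tfrac12X_f).
\]
Since $\om_T$ is constant,
\[
k_+^*\om_N-k_-^*\om_N=ds\we d(\pa_sf)+d(\iota_{X_f}\om_T)=0 .
\]
So $k_+\circ k_-^{-1}$ extends to a symplectomorphism $\Phi$ that commutes with translations in $\eta$. For this $\Phi$, equation \eqref{avg} says that the 5--form
\[
P(f)=k_-^*\theta\we k_+^*\kappa^*\im\Om
\]
vanishes.

By \eqref{orth}, the form $\theta\we\kappa_t^*\im\Om$ vanishes on $Y$. So $\int_YP(f)=0$ by homotopy invariance, and $P(0)=O(t^\infty)$ by \eqref{moser}. The linearization at $0$ is
\[
(\theta\we\mathrm{Lie}_{W_f}\kappa^*\im\Om)|_Y-\tfrac12\mathrm{Lie}_{X_f}P(0).
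\]
Up to $O(t^\infty)$, this is the operator $\cD$ for $\Psi=\kappa_t^*\im\Om$. Part \ref{linear} applies to that operator, with the K\"ahler form $\om_B+t\om_T$ and $c=t$. These metrics are bounded above as $t\to0$. So \eqref{symbol} bounds the symbol below by a constant multiple of $t$. Lemma \ref{ift}, with $\delta=t$, now gives a smooth solution with $\|f\|_{C^3}\le t$.

Set $\Psi=\Phi^*\kappa^*\im\Om$, and consider its forms $\beta(s,v)$. They tend to $\im\Om_s$ uniformly as $t\to0$. They obey $\beta\we\theta=0$ by \eqref{avg}, and $\beta\we\om_T=0$ because $\om_\ve\we\Om=0$. Thus, for small $\ve$, all the forms
\begin{equation}\label{path}
(1-\tau)\im\Om_s+\tau\beta(s,v),\qquad0\le\tau\le1,
\end{equation}
are allowed and have smooth theta divisors. Write $\Theta_{s,v}=\Theta(\beta(s,v))$.

\emph{Fix such an $\ve=1/k$ from now on}, and set $\om=k\om_\ve$. Use $\kappa\circ\Phi$ to identify $\{|\eta|<1/2\}$ with an open set in $X$. Then $\om=\om_N$ and $\im\Om=\Psi$ there. By Part \ref{linear}, the operator $\cD$ for this $\Psi$ is elliptic, and $\cD f$ can be any 5--form on $Y$ with integral zero.
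\end{ppart}

\section{Special Lagrangians}\label{s4}

The metric is now fixed, and the small parameter is $h=1/m$. Near a point $(s,v)$ of $Y$ and at scale $h$, the special Lagrangian will look like the product of a line with the curve $\Theta_{s,v}$. The argument has five parts.

\begin{ppart}
This part treats the slow variable $v$ and the fast variable $p=mv$ as independent. Let $\cN$ be the space of points $(s,\xi,v,p)\in\R\times\R\times T\times T'$, modulo $(s,\xi,v,p)\sim(s+2\pi,\xi,Av,Ap)$.

For each real $h\geq0$, the equation $dv=h\,dp$ defines a foliation of $\cN$. The leaves have local coordinates $(s,\xi,p)$, and they carry the symplectic form of $N'$. A function on $\cN$ has a leafwise Hamiltonian vector field. This field depends smoothly on $h$, including at $h=0$, where $v$ is constant on leaves.

Define $\pi_h(s,\xi,v,p)=(s,h^2\xi,v)\in N$. On leaves, $\pi_h^*\om_N$ is $h^2$ times the symplectic form. Under $\pi_h$, each $dv$ contributes a factor of $h$ and $d\eta$ contributes $h^2$. So for any 3--form $\Xi$ defined near $Y$, the leafwise form
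\[
[\Xi]_h=h^{-2}\pi_h^*\Xi
\]
extends smoothly to $h=0$ where $\xi$ is bounded. Its value there is $ds\we(\iota_{\pa_s}\Xi)|_T$, evaluated at $(s,0,v)$ and viewed as a form in $p$. In particular,
\[
[\Psi]_0=ds\we\beta(s,v).
\]

Let $\cL\subset\cN$ be the inverse image of $L'$ under the map that forgets $v$. It is compact, and for every $h$ it meets each leaf in a Lagrangian. When $h=1/m$, the set $\{p=mv\}$ is a leaf, and $\pi_h$ identifies it with $N$. This leaf meets $\cL$ in $L'_m$.
\end{ppart}

\begin{ppart}
This part sets up an induction. The claim is that for every $n\geq1$ there are two families, both smooth in $h\geq0$ near $0$:
\begin{itemize}
\item Hamiltonian diffeomorphisms $\Phi_h$ of $N$, with $\Phi_0$ the identity.
\item Diffeomorphisms $j_h$ of $\cN$ that are compositions of leafwise Hamiltonian flows of functions independent of $\xi$. The map $j_0$ preserves $s$ and $v$, and takes $\Theta_s$ to $\Theta_{s,v}$.
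\end{itemize}
They are to have the property that, on the leaves of $\cL$,
\begin{equation}\label{error}
j_h^*[\Phi_h^*\Psi]_h=e_h\,\mu\quad\text{with}\quad e_h=O(h^n).
\end{equation}
Here $e_h$ is a smooth function of $h$ and the point of $\cL$.

For $n=1$, take $\Phi_h$ to be the identity. The path \eqref{path} gives an isotopy from $\Theta_s$ to $\Theta_{s,v}$, which is exact by Step \ref{rotate}. Normalize its Hamiltonians to have mean zero on each curve. Extend them to a smooth, $\tau$--dependent function of $(s,v,p)$, and let $j_h$ be the time one map of its leafwise flow. Then $e_0=0$, because $\beta(s,v)$ vanishes on $\Theta_{s,v}$.

Now suppose that $e_h=h^ne+O(h^{n+1})$. Let $\bar e(s,v)=\int_{\Theta_s}e\,\theta$. The next part removes $\bar e$, and the one after removes the rest of $e$.
\end{ppart}

\begin{ppart}
The first point is that $\bar e$ has mean zero on $Y$. Take $h=1/m$. The map $\Phi_h\pi_hj_h$, viewed as a map from $L'_m$ to $X$, is homotopic to the inclusion of the 3--manifold
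\[
\{(w,v):w=s\text{ is real and }mv\in\Theta_s\}.
\]
The form $\im\Om$ restricts to this manifold as $ds\we\im\Om_s=0$. Therefore
\[
0=\frac{h^{-n}}{dm^4}\int_{L'_m}e_h\,\mu=\int_{L'}\Bigl(\frac1{dm^4}\sum_{mv=p}e\Bigr)\mu+O(h).
\]
The expression in parentheses is a Riemann sum for the mean of $e$ over $v\in T$. Letting $m\to\infty$ shows that $\bar e$ has mean zero.

By Part \ref{averaged}, there is a function $f$ on $Y$ with $\cD f=-\bar e\,ds\we\theta^2/2$. Replace $\Phi_h$ by $\Phi_h\circ\exp(h^nW_f)$. This changes $\Phi_h^*\Psi$ by $h^n\mathrm{Lie}_{W_f}\Psi+O(h^{n+1})$. It therefore changes $e\mu$ by $j_0^*[\mathrm{Lie}_{W_f}\Psi]_0$. Integration over $\Theta_{s,v}$ is the same as wedging with $\theta$, so the change in $\bar e$ is $-\bar e$. We may thus assume that $\bar e=0$.
\end{ppart}

\begin{ppart}
Let $F(s,v,p)$ be a function on $\cN$, and replace $j_h$ by its composition with the time $h^n$ leafwise flow of $F$. This does not change $j_0$. It changes $e\mu$ by the pullback under $j_0$ of
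\[
ds\we d_p\bigl(\iota_{X_F}\beta(s,v)\bigr),
\]
where $X_F$ is the Hamiltonian vector field of $F$ in the variable $p$.

The 1--form $\iota_{X_F}(\om_T+i\lambda\beta)$ has pure type for $J_\beta$, and its real part is $-d_pF$. So its imaginary part restricts to the holomorphic curve $\Theta_{s,v}$ as $\pm{*dF}$. The change is thus $\pm\lambda^{-1}ds\we d{*dF}$, which involves only the Laplacian of $F$ on $\Theta_{s,v}$.

Since $\bar e=0$, there is a unique function of mean zero on each curve for which this change cancels $e\mu$. It depends smoothly on $(s,v)$. Let $F$ be any smooth extension. Then \eqref{error} holds with $n+1$ in place of $n$, and the induction is complete.
\end{ppart}

\begin{ppart}
This last part removes the remaining error. Fix a large $n$, and take $h=1/m$. Choose a metric $g_0$ on $L'$ with volume form $\mu$, and a Weinstein neighborhood of $L'$ in $N'$. Lift both to $L'_m$ by \eqref{cover}. The manifolds $(L'_m,g_0)$ have uniformly bounded geometry, and volume proportional to $h^{-4}$.

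For large $m$, the map $\Phi_h\pi_hj_h$ embeds the lifted neighborhood in $X$. It pulls $\om$ back to $h^2$ times the canonical form of $T^*L'_m$. The pullback of $h^{-2}\im\Om$ has all derivatives bounded independently of $m$, since it is the restriction to a leaf of a smooth family of forms on a compact subset of $\cN$.

For a function $u$ on $L'_m$, let $P(u)\mu$ be the restriction of $h^{-2}\im\Om$ to the graph of $du$. This graph is an embedded Lagrangian in $X$. The integral of $P(u)\mu$ is zero, by the homotopy argument given above. By \eqref{error}, $P(0)=O(h^n)$ in every $C^k$ norm.

Let $g$ be the metric that $X$ induces on the zero section. The embedding preserves $s$ and scales the fiber directions by $h$. So $g$ lies between constant multiples of $h^2g_0$ and $g_0$, and its derivatives are bounded. On the zero section, the ratio of $h^{-2}\re\Om$ to $\mu$ is also bounded with all derivatives. It is bounded away from zero, because $\re\Om$ is nonzero on the planes $\Pi_p$ of Part \ref{linear}. By \eqref{mclean},
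\[
P'(0)u\;\mu=\pm h^2\,d\bigl(\iota_{\nabla u}\,h^{-2}\re\Om\bigr)+d\bigl(\iota_{W^\top}P(0)\mu\bigr).
\]
Here $\nabla$ is the $g$--gradient. The vector $W^\top$ depends linearly on $du$, with coefficients bounded in $C^5$ by a fixed power of $1/h$.

The hypotheses of Lemma \ref{ift} therefore hold with $\delta=h$, and with an exponent $C$ that does not depend on $n$. Choose $n$ as the lemma requires. For all large $m$, it gives a smooth $u$ with $P(u)=0$ and $\|u\|_{C^3}\le h$.

Let $L_m\subset X$ be the graph of $du$. It is an embedded special Lagrangian, and it is diffeomorphic to $L'_m$. The first assertion of the theorem then follows from Section \ref{s2}. By Mostow rigidity, no two of the $L_m$ are diffeomorphic. Finally, $L_m$ lies within $O(h)$ of $Y$, and every point of $Y$ lies within $O(h)$ of $L_m$. This is the second assertion. \qed
\end{ppart}

\end{document}
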